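\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\M{{\mathcal M}}
\def\G{{\mathcal G}}
\def\B{{\mathcal B}}
\def\g{{\mathfrak g}}
\def\Rae{{\R_{\mathrm{an},\exp}}}
\def\tr{{\operatorname{tr}}}
\def\re{{\operatorname{Re}\,}}
\def\im{{\operatorname{Im}\,}}

\begin{document}

\title[The complex structure in hyperbolic coordinates]{The complex structure of Teichm\"uller space in hyperbolic coordinates: convergence, tameness and transcendence}
\author{Claude}
\date{Autonomous unpublished manuscript}

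\maketitle

\begin{abstract}
We show that holomorphic coordinates on the compactified moduli space are convergent power series in the Fenchel-Nielsen coordinates and in one explicit exponential for each short geodesic. It follows that the Weil-Petersson metric has a convergent expansion at the boundary, and that uniformization is definable in an o-minimal structure. Then we prove that the complex structure in shear coordinates, and the Weil-Petersson metric in algebraic coordinates, satisfy no algebraic differential equations beyond the K\"ahler condition. Finally, we show that surfaces with both algebraic traces and algebraic moduli are sparse.
\end{abstract}

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ labelled punctures, where $d=3g-3+n\geq 1$. A point of the Teichm\"uller space $T(S)$ is both a hyperbolic metric and a complex structure on $S$. The first description gives the Fenchel-Nielsen and the shear coordinates, in which the Weil-Petersson K\"ahler form $\omega$ has constant coefficients. The second makes $T(S)$ a complex manifold and the moduli space $\M$ an algebraic variety. The problem of passing from one description to the other goes back to Klein and Poincar\'e. On tangent spaces it asks for the almost complex structure $J$ of $T(S)$ in hyperbolic coordinates.

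Kerckhoff observed that $J$ is the Hilbert transform on Zygmund vector fields (see \cite{NV}). \v Sari\'c \cite{Sa} wrote the Hilbert transform and the Weil-Petersson metric as infinite series in shear coordinates, and recovered from them Masur's theorem \cite{Ma} on the extension of the metric to the boundary. Riera \cite{Ri} gave a related series for closed geodesics. Two questions remain. What is the exact form of the complex structure near the boundary? Can the series be summed in closed form, or do they at least satisfy a differential equation? We answer both questions, and the first answer is used to obtain the second.

Let $(\ell_j,\tau_j)$ be the Fenchel-Nielsen coordinates of a pants decomposition $\gamma_1,\ldots,\gamma_d$, and put
\begin{equation}\label{eq:q}
\theta_j=\frac{2\pi\tau_j}{\ell_j},\qquad q_j=\exp\Big(-\frac{2\pi^2}{\ell_j}+i\theta_j\Big).
\end{equation}
Let $X_0$ be a noded surface obtained by pinching $\gamma_1,\ldots,\gamma_k$. Write $\ell=(\ell_1,\ldots,\ell_k)$, $q=(q_1,\ldots,q_k)$ and $x=(\ell_j,\theta_j)_{j>k}$, and let $x^0$ be the value of $x$ at $X_0$. Let $(t,u)\in\C^k\times\C^{d-k}$ be holomorphic coordinates centered at $X_0$ on its universal deformation, such that the $j$-th node persists exactly on $t_j=0$. Plumbing coordinates are an example. Put $s_j=1/\log(1/|t_j|)$.

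\vskip .2 cm

\noindent {\bf Theorem 1.} {\it There are holomorphic functions $a_1,\ldots,a_k$ and a holomorphic map $b$, defined near $(0,0,x^0)$ and even in each of $\ell_1,\ldots,\ell_k$, such that near $X_0$
$$
t_j=q_j\exp a_j(\ell,q,x),\qquad u=b(\ell,q,x).
$$
Conversely, $x$ and the functions $\ell_j$, $2\pi^2/\ell_j-1/s_j$ and $\theta_j-\arg t_j$, for $j\leq k$, are convergent power series in $s,t,\bar t,u,\bar u$.}

\vskip .2 cm

\noindent {\bf Theorem 2.} {\it Near $X_0$, the matrix of $J$ in the coframe $d\ell_j/\ell_j^2$, $d\theta_j$, $dx$ $(j\leq k)$ is a convergent power series in $\ell,q,\bar q,x-x^0$. The coefficients of the Weil-Petersson metric in the coframe $dt_j/t_j$, $du$ are convergent power series in $s,t,\bar t,u,\bar u$.}

\vskip .2 cm

The leading term of the metric is due to Masur \cite{Ma}, and a second term was found by Obitsu and Wolpert \cite{OW}. Mazzeo and Swoboda \cite{MS} and Melrose and Zhu \cite{MZ} obtained complete asymptotic expansions, in which logarithms of $\ell_j$ or $s_j$ are allowed. Theorem 2 shows that these logarithms do not occur, and that the expansion converges to the metric once the exponentially small variables $t,\bar t$ are included.

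Several ingredients of Theorem 1 are known. Wolf \cite{Wf} and Wolf and Wolpert \cite{WW} studied analytic dependence on a short length and compared the two real analytic structures at the boundary. For fixed positive lengths, the holomorphic dependence on $q$ is that of McMullen's complex earthquakes \cite{Mc}. The hypergeometric model of a pair of pants in Section 3 appears in the physics literature \cite{HJ}, \cite{Fi}. The point of Theorem 1 is that the dependence on $\ell$ and $q$ is jointly holomorphic at $\ell=q=0$.

A set $\{0<\ell_j\leq L,\ |\theta_j|\leq L\text{ for all }j\}\subset T(S)$ is called a {\it Bers region}. By a theorem of Bers, finitely many such regions cover $\M$. Fix a projective embedding of the Deligne-Mumford compactification $\overline{\M}$, defined over $\Q$, and let $\pi:T(S)\to\M$ be the projection.

\vskip .2 cm

\noindent {\bf Theorem 3.} {\it The restrictions of $\pi$, of $J$ and of the Weil-Petersson metric to a Bers region are definable in the o-minimal structure $\Rae$. This holds in Fenchel-Nielsen, trace and shear coordinates.}

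\vskip .2 cm

This is the analogue for Fuchsian uniformization of the definability of theta functions \cite{PS} and of period maps \cite{BKT}.

Our main result shows that the series above cannot be replaced by a finite expression. We call a function {\it tame} if it is real analytic on all of $T(S)$ and definable there in $\Rae$. Polynomials in lengths, twists, shears and their exponentials are tame.

\vskip .2 cm

\noindent {\bf Theorem 4.} {\it
\begin{enumerate}
\item[(i)] Write $J$ in Fenchel-Nielsen coordinates, or in shear coordinates if $n>0$. Suppose that a polynomial with tame coefficients in the entries of $J$ and their partial derivatives vanishes identically. Then it also vanishes for every local real analytic complex structure which is K\"ahler with respect to $\omega$.
\item[(ii)] Let $m=(m_1,\ldots,m_d)$ be algebraically independent rational functions on $\M$, and let $g_{a\bar b}$ be the Weil-Petersson metric in the coordinates $m$. Every polynomial identity between $m$, $\bar m$, the $g_{a\bar b}$ and their partial derivatives holds for all K\"ahler metrics on open subsets of $\C^d$.
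\item[(iii)] The accessory parameter $c(t)$ of the Fuchsian uniformization of $\C\setminus\{0,1,t\}$ satisfies no nontrivial algebraic partial differential equation in $t$ and $\bar t$.
\end{enumerate}}

\vskip .2 cm

Thus the curvature of the Weil-Petersson metric satisfies no algebraic identity, of any order, that fails for some K\"ahler metric. Also, the derivatives of $J$ generate a field of infinite transcendence degree. Hence the Hilbert transform in shear coordinates is not a finite combination of algebraic, elementary, elliptic or modular functions, or of any other solutions of algebraic ordinary differential equations.

The proof has two parts. First we show that the mapping class group is Zariski dense, in a strong sense, among jets of symplectic maps (Proposition \ref{prop:dense}). For the four-holed sphere, the algebraic form of this statement is the computation of the Malgrange pseudogroup by Cantat and Loray \cite{CL}. Like them, we rely on Cartan's ideas about transitive Lie algebras. Second, Theorem 1 allows us to twist $m$ by a fraction of a Dehn twist while leaving $\bar m$ fixed, without destroying any differential equation (Lemma \ref{lem:separate}). An earlier transcendence result in this direction is the Zariski density of Bers slices, due to Dumas and Kent \cite{DK}.

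Finally, we give an arithmetic application. Let $\tr_\delta=2\cosh(\ell_\delta/2)$, and fix closed curves $\delta_1,\ldots,\delta_r$ whose lengths embed $T(S)$ in $\R^r$.

\vskip .2 cm

\noindent {\bf Theorem 5.} {\it Let $\B$ be a Bers region, $D\geq1$ and $\epsilon>0$. There is a constant $C$ with the following property. For every $H\geq 1$, there are at most $CH^\epsilon$ points $X\in\B$ for which $\pi(X)$ and all $\tr_{\delta_i}(X)$ are algebraic of degree at most $D$ and height at most $H$.}

\vskip .2 cm

We do not know whether the number of such points stays bounded as $H\to\infty$.

\section{Hyperbolic and complex coordinates on $T(S)$}

We collect the known facts used below. All curves are essential and non-peripheral.

The Fenchel-Nielsen coordinates of a pants decomposition are global real analytic coordinates on $T(S)$. We normalize the Weil-Petersson metric so that Wolpert's formula \cite{Wo1} reads
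\begin{equation}\label{eq:wolpert}
\omega=\sum_{j=1}^d d\ell_j\wedge d\tau_j .
\end{equation}
The direction and the origin of the twists are fixed in Section 4. The differentials of the lengths of simple closed curves span every cotangent space (see \cite{Wo2}).

Let $\delta$ be a simple closed curve which crosses $\gamma_1$ exactly $\iota>0$ times. Then $\ell_\delta$ is a strictly convex function of $\tau_1$, and $\ell_\delta/|\tau_1|\to\iota$ as $\tau_1\to\pm\infty$ (see \cite{Ke}, \cite{Wo2}). The holonomy of $\delta$ is a product containing one translation by $\pm\tau_1$ for each crossing. Therefore
\begin{equation}\label{eq:trace}
\tr_\delta=\sum_{\nu=-\iota}^{\iota}c_\nu e^{\nu\tau_1/2},\qquad c_{\pm\iota}>0,
\end{equation}
where the $c_\nu$ are real analytic functions of the other coordinates. All traces are semialgebraic functions of the $e^{\ell_j}$ and $e^{\tau_j}$. Conversely, these functions and the exponentials of the shears are semialgebraic functions of finitely many traces (see \cite[Chapter 3]{Bu}; the exponential of a shear is a cross-ratio of parabolic fixed points).

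A stable pointed curve $X_0$ has a universal deformation over a neighborhood $B$ of $0\in\C^d$ (see \cite[Chapter XI]{ACG}). Every holomorphic family of stable pointed curves with central fiber $X_0$ is locally its pull-back by a holomorphic map to $B$. Near the $j$-th node the universal family has the equation $zw=t_j$, up to a unit. The locus $t=0$ is locally the Teichm\"uller space of the noded surface, and the map $B\to\overline{\M}$ is holomorphic.

The structure $\Rae$ is generated by the semialgebraic sets, the real exponential function, and the restrictions of real analytic functions to compact boxes. We say {\it definable} for definable in $\Rae$, and we treat real and imaginary parts separately. Definable maps are closed under composition, inversion and differentiation. The structure is {\it o-minimal} \cite{DM}: every definable subset of $\R$ is a finite union of points and intervals. By the above, the changes between Fenchel-Nielsen, trace and shear coordinates are definable on all of $T(S)$. Hence the notion of a tame function does not depend on the choice among them.

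\section{Pairs of pants and the hypergeometric equation}

For $\lambda>0$, the annulus $e^{-\pi/\lambda}<|Z|<1$ has the hyperbolic metric
$$
\frac{\lambda\,|dZ|}{|Z|\sin(\lambda\log(1/|Z|))}.
$$
Its closed geodesic is the circle of radius $r(\lambda)=e^{-\pi/(2\lambda)}$ and has length $2\pi\lambda$. The function $Z^{-i\lambda}$ is a developing map to the upper half-plane. For $\lambda=0$ we take the punctured disk, with $r(0)=0$ and developing map $-i\log Z$. In both cases the Schwarzian derivative of the developing map is $(1+\lambda^2)/(2Z^2)$.

Now let $\lambda=(\lambda_0,\lambda_1,\lambda_\infty)\in[0,\infty)^3$. Let $P_\lambda$ be the pair of pants with boundary lengths $2\pi\lambda_a$, where length zero means a cusp. By the collar lemma, its three ends have disjoint neighborhoods with coordinates $Z_a$ as above, lying on the side $|Z_a|\geq r(\lambda_a)$. We normalize $Z_a$ to be positive on the seam leading to the next end in the cyclic order $0,1,\infty$.

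Attach the disks $|Z_a|\leq r(\lambda_a)$ to $P_\lambda$. The result is a sphere with three marked points, which we identify conformally with $(\hat\C;0,1,\infty)$. The seams then lie on the real axis, and each $Z_a$ becomes a local coordinate at $a\in\hat\C$.

\begin{lemma}\label{lem:pants}
Fix $\lambda^0\in[0,\infty)^3$. There are radii $R_a>r(\lambda_a^0)$, with $R_a$ depending only on $\lambda_a^0$, and a neighborhood $\Lambda\subset\C^3$ of $\lambda^0$, such that the inverses of the coordinates $Z_a$ extend to holomorphic maps
$$
\psi_a:\{|Z|<R_a\}\times\Lambda\to\hat\C .
$$
For each $\lambda\in\Lambda$ the three maps are injective, have disjoint images, and satisfy $\psi_a(0,\lambda)=a$. They are even in each variable $\lambda_a$ for which $\lambda_a^0=0$.
\end{lemma}

\begin{proof}
The coordinates $Z_a$ depend continuously on $\lambda\in[0,\infty)^3$. Indeed, the complement of small fixed disks $|Z_a|<\epsilon$ varies continuously. Hence the spheres for nearby values of $\lambda$ are related by quasiconformal maps with dilatation close to $1$ which preserve $Z_a$ on these disks. By symmetry it is enough to study $Z_0$. Write $Z_0=cz+O(z^2)$, where $c=c(\lambda)>0$ is continuous.

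The developing map of $P_\lambda$ continues over the three punctured disks. Its Schwarzian derivative is holomorphic on $\C\setminus\{0,1\}$ and has double poles with known leading terms. It therefore equals $2U_\lambda$, where
$$
U_\lambda(z)=\frac{1+\lambda_0^2}{4z^2}+\frac{1+\lambda_1^2}{4(1-z)^2}+\frac{1+\lambda_0^2+\lambda_1^2-\lambda_\infty^2}{4z(1-z)} .
$$
The equation $y''+U_\lambda y=0$ has the solutions $y_\pm=z^{(1\pm i\lambda_0)/2}F_\pm(z,\lambda)$ with $F_\pm(0,\lambda)=1$. Explicitly,
$$
F_\pm=(1-z)^{\frac{1+i\lambda_1}{2}}\,{}_2F_1\Big(\tfrac{1\pm i\lambda_0+i\lambda_1+i\lambda_\infty}{2},\tfrac{1\pm i\lambda_0+i\lambda_1-i\lambda_\infty}{2};1\pm i\lambda_0;z\Big).
$$
The functions $F_\pm$ are holomorphic in $\lambda$ near $\R^3$. They are even in $\lambda_1$ and $\lambda_\infty$ because $U_\lambda$ is, and they are exchanged by $\lambda_0\mapsto-\lambda_0$. The functions $Y_\pm=Z_0^{(1\pm i\lambda_0)/2}(Z_0')^{-1/2}$ solve the same equation. Comparing leading terms gives $Y_\pm=c^{\pm i\lambda_0/2}y_\pm$. In particular $F_\pm$ has no zeros in the domain of $Z_0$, and for $\lambda_0>0$
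\begin{equation}\label{eq:Z}
Z_0=c\,z\exp\Big(\frac{1}{i\lambda_0}\log\frac{F_+}{F_-}\Big).
\end{equation}

We compute $c$ when all $\lambda_a$ are positive. Let $\tilde y_\pm\sim(1-z)^{(1\pm i\lambda_1)/2}$ be the corresponding solutions at $z=1$. Let $\tilde Y_\pm=\tilde c^{\,\pm i\lambda_1/2}\tilde y_\pm$, where $\tilde c$ is the coefficient of $1-z$ in $Z_1$. Along $(0,1)$ both $Y_-/Y_+$ and $\tilde Y_-/\tilde Y_+$ are developing maps of $P_\lambda$ to the upper half-plane. So the matrix expressing $Y_\pm$ in terms of $\tilde Y_\pm$ is a complex number $\kappa$ times a real matrix. Its determinant is the ratio $-\lambda_0/\lambda_1$ of the Wronskians. Thus $\kappa^2$ is real, and the product of any two entries is real.

Gauss's connection formula gives $y_+=\alpha\tilde y_++\beta\tilde y_-$ with $\alpha\beta=|\Gamma(i\lambda_1)|^2G(\lambda)$, where
$$
G(\lambda)=\Gamma(1+i\lambda_0)^2\Big/\prod_{\pm,\pm}\Gamma\Big(\frac{1+i\lambda_0\pm i\lambda_1\pm i\lambda_\infty}{2}\Big).
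$$
The product of the two entries in the row of $Y_+$ is $c^{i\lambda_0}\alpha\beta$. Hence $\lambda_0\log c+\arg G\in\pi\Z$. Take the continuous branch of $\arg G$ which vanishes for $\lambda_0=0$, where $G$ is positive. The multiple of $\pi$ is constant by continuity, and letting $\lambda_0\to0$ shows that it is zero. Therefore
\begin{equation}\label{eq:c}
\log c=-\frac{\arg G(\lambda)}{\lambda_0}=-\frac{1}{2i\lambda_0}\log\frac{G(\lambda_0,\lambda_1,\lambda_\infty)}{G(-\lambda_0,\lambda_1,\lambda_\infty)} .
\end{equation}

The logarithms in (\ref{eq:Z}) and (\ref{eq:c}) are odd in $\lambda_0$, so the division by $\lambda_0$ creates no singularity. Both right-hand sides are holomorphic for $\lambda$ near $\lambda^0$ and even in every variable. By continuity they represent $Z_0$ and $\log c$ also when some $\lambda_a$ vanish. Formula (\ref{eq:Z}) is valid on any relatively compact subdisk of the domain of $Z_0$ at $\lambda^0$, because $F_\pm$ stays free of zeros there for $\lambda$ near $\lambda^0$. Choose each $R_a$ slightly smaller than the outer radius of the standard collar. Injectivity and disjointness hold at $\lambda^0$ on slightly larger disks, so they persist for nearby $\lambda$.
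\end{proof}

\section{Holomorphic coordinates near the boundary}

Let $Z$ and $W$ be the coordinates of Section 3 on the two sides of $\gamma_j$, with $\lambda_j=\ell_j/2\pi$. The map $Z\mapsto q_j/Z$ is an isometry of the annulus $e^{-\pi/\lambda_j}<|Z|<1$ which exchanges the two sides of the geodesic, since $|q_j|=e^{-\pi/\lambda_j}$. Hence the Fenchel-Nielsen gluing along $\gamma_j$ is exactly
\begin{equation}\label{eq:glue}
ZW=q_j .
\end{equation}
This fixes the direction and the origin of the twists.

\begin{proof}[Proof of Theorem 1]
We regard $p=(\ell_1^2,\ldots,\ell_k^2,q_1,\ldots,q_k,x)$ as independent complex variables near $(0,0,x^0)$. For $j>k$ we define $q_j$ by (\ref{eq:q}); it is a nonvanishing holomorphic function of $x$.

Take one copy of $\hat\C$ for each pair of pants, with the charts $\psi_a$ of Lemma \ref{lem:pants}. The charts depend holomorphically on $p$. For each $j$, remove the two disks belonging to $\gamma_j$ and insert
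$$
\{(Z,W):\ ZW=q_j,\ |Z|<R_j,\ |W|<R_j\},
$$
attaching it near its two ends by the charts $\psi_a$. This is possible because $|q_j|<R_j^2$. The marked points which correspond to punctures of $S$ are kept. We obtain a holomorphic family of stable pointed curves with smooth total space.

If $x$ is real and $\ell=q=0$, the fiber is the noded surface with coordinates $x$. If $\ell_j>0$, $x$ is real and $q$ is given by (\ref{eq:q}), then by (\ref{eq:glue}) the fiber is the hyperbolic surface with the given Fenchel-Nielsen coordinates.

The family is the pull-back of the universal deformation of $X_0$ by a holomorphic map $p\mapsto(t(p),u(p))$. The function $t_j(p)$ vanishes exactly where the $j$-th node persists, that is, on $q_j=0$. Near that node the total space is $zw=t_j(p)$, up to a unit. Since the total space is smooth, $dt_j\neq0$ along $q_j=0$. Thus $t_j/q_j$ is a unit. This proves the first statement.

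For the converse, let $\ell$ and $x$ be real and let $q$ be an independent complex variable. Define a real analytic map $(\ell,q,x)\mapsto(s,t,u)$ by
$$
s_j=\frac{\ell_j}{2\pi^2-\ell_j\,\re a_j},\qquad t_j=q_je^{a_j},\qquad u=b .
$$
At $(0,0,x^0)$ we have $ds_j=d\ell_j/2\pi^2$ and $dt_j=e^{a_j}dq_j$. The derivative $\partial b/\partial x$ is invertible there, because $x\mapsto b(0,0,x)$ is the Fenchel-Nielsen parametrization of the Teichm\"uller space of the noded surface. Hence the map has a real analytic local inverse.

The condition $\ell_j>0$, $|q_j|=e^{-2\pi^2/\ell_j}$ is equivalent to $s_j>0$, $|t_j|=e^{-1/s_j}$. So the inverse map computes the Fenchel-Nielsen coordinates of the fiber over $(t,u)$. Thus $\ell_j$, $x$ and $a_j$ are convergent power series in $s,t,\bar t,u,\bar u$. Finally, $2\pi^2/\ell_j-1/s_j=\re a_j$ and $\theta_j-\arg t_j=-\im a_j$.
\end{proof}

\section{The Weil-Petersson metric and definability}

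\begin{proof}[Proof of Theorem 2]
For $j\leq k$ put
$$
\eta_j=\frac{dq_j}{q_j}=2\pi^2\frac{d\ell_j}{\ell_j^2}+i\,d\theta_j .
$$
The forms $dt_j/t_j=\eta_j+da_j$ and $du=db$ are a basis of the $(1,0)$-forms. For a holomorphic function $F(\ell,q,x)$ we have
$$
dF=\sum_{j\leq k}\Big(\frac{\ell_j^2}{2\pi^2}\fr{\partial F}{\partial\ell_j}\,\re\eta_j+q_j\frac{\partial F}{\partial q_j}\,\eta_j\Big)+\frac{\partial F}{\partial x}\,dx .
$$
Hence these $(1,0)$-forms have analytic coefficients in the coframe $\re\eta_j,\im\eta_j,dx$. At $(0,0,x^0)$ they reduce to $\eta_j+(\partial a_j/\partial x)dx$ and $(\partial b/\partial x)dx$, which together with their conjugates form a basis. This gives the statement about $J$.

By (\ref{eq:wolpert}),
$$
\omega=\sum_{j\leq k}\frac{\ell_j^3}{4\pi^3}\,\re\eta_j\wedge\im\eta_j+\sum_{j>k}d\ell_j\wedge d\tau_j,\qquad \eta_j=\frac{dt_j}{t_j}-da_j .
$$
By Theorem 1, every function in this formula is a convergent power series in $s,t,\bar t,u,\bar u$. Since $ds_j=s_j^2\,\re(dt_j/t_j)$, the differential of such a series has coefficients of the same kind in the coframe $dt_j/t_j$, $du$ and its conjugate. The statement about the metric follows.
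\end{proof}

The last formula shows that the coefficient of $|dt_j/t_j|^2$ is $2\pi^3s_j^3(1+O(s_j))$, in agreement with Masur's estimate.

\begin{proof}[Proof of Theorem 3]
The closure of a Bers region in the coordinates $(\ell_j,\theta_j)$ is the compact box $[0,L]^d\times[-L,L]^d$. Each point of the box determines a possibly noded surface $X_0$, by pinching the curves with $\ell_j=0$. Apply Theorem 1 at $X_0$. On a small box around the point, $\pi$ is the composition of $(\ell,\theta,x)\mapsto(\ell,q,x)$ with restricted analytic maps. The first map is definable because $\theta$ is bounded. By Theorem 2, $J$ is definable on this box as well, and so is the metric $\omega(\cdot,J\cdot)$. Finitely many small boxes cover the large one. The changes to trace and shear coordinates are definable by Section 2.
\end{proof}

\section{Dehn twists and symplectic jets}

Let $\gamma$ be a simple closed curve and let $a\in\R$. The {\it fractional twist} $\phi^\gamma_a:T(S)\to T(S)$ is given by $\tau_\gamma\mapsto\tau_\gamma+a\ell_\gamma$ in any pants decomposition containing $\gamma$. Up to sign, this is the Hamiltonian flow of $\ell_\gamma^2/2$. For $a\in\Z$ it is a power of the Dehn twist. Let $\G$ be the group generated by all fractional twists.

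Let $G_N$ be the group of $N$-jets of symplectic maps $(\R^{2d},0)\to(\R^{2d},0)$. It is a real algebraic group, and it is connected because it is an extension of $Sp(2d,\R)$ by a unipotent group. For $X\in T(S)$, let $\mathcal S^N_X$ be the manifold of $N$-jets at $X$ of local symplectic maps of $T(S)$. Fenchel-Nielsen coordinates identify it with $T(S)\times G_N$. Its tangent space at the identity is the space of $N$-jets of Hamiltonian vector fields, that is, of $(N+1)$-jets of functions modulo constants.

\begin{lemma}\label{lem:lie}
Let $\g$ be the Lie algebra generated under the Poisson bracket by the constants and the functions $\ell_\gamma^2$, for $\gamma$ simple. There is a point $X\in T(S)$ at which every finite jet of a real function is the jet of an element of $\g$.
\end{lemma}

\begin{proof}
If $\gamma$ and $\delta$ cross, then $\{\ell_\gamma,\ell_\delta\}$ is not identically zero, by strict convexity. By Baire's theorem we can choose $X$ such that all these brackets are nonzero at $X$. Let $\hat\g$ be the set of formal power series at $X$ each of whose finite jets is the jet of an element of $\g$. It is a Lie algebra, and we must show that it contains every series.

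\vskip .1 cm

We first prove that $\ell_\delta\in\hat\g$ for every simple $\delta$. Let $\mathcal L$ be a linear functional on $N$-jets at $X$ which vanishes on $\g$, extended complex linearly. Choose $\gamma$ crossing $\delta$ exactly $\iota>0$ times. The analytic function
$$
a\mapsto\mathcal L(\ell_\delta^2\circ\phi^\gamma_a)
$$
vanishes identically, because its derivatives at $0$ are the values of $\mathcal L$ on iterated brackets of $\ell_\gamma^2$ with $\ell_\delta^2$.

We continue this identity to complex $a$. By (\ref{eq:trace}), $\tr_\delta\circ\phi_a^\gamma$ is an entire function of $a$, and its value at $X$ has period $p=4\pi i/\ell_\gamma(X)$. Let $a$ go once around the rectangle with vertices $\pm R$ and $\pm R+p$, starting at $0$, where $R$ is large. On the horizontal sides the trace is real and greater than $2$. On each vertical side one extreme term of (\ref{eq:trace}) dominates, and the trace makes $\iota$ positive turns around the segment $[-2,2]$. So the germ of $\ell_\delta$ at $X$ continues along the loop and returns as $\ell_\delta+8\pi i\iota$. Hence $\mathcal L$ vanishes on $(\ell_\delta+8\pi i\iota)^2$. It also vanishes on $\ell_\delta^2$ and on constants, so it vanishes on $\ell_\delta$. This proves that $\ell_\delta\in\hat\g$.

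\vskip .1 cm

Let $V=T_X^*T(S)$, and let $\g^j\subset S^jV$ be the space of degree $j$ terms of those elements of $\hat\g$ which vanish to order at least $j$. Then $\{\g^i,\g^j\}\subset\g^{i+j-2}$ for the constant Poisson bracket on the symmetric algebra of $V$. Put $v_\gamma=d\ell_\gamma(X)$. These vectors span $V$, so $\g^1=V$. Since $(\ell_\gamma-\ell_\gamma(X))^2\in\hat\g$, we have $v_\gamma^2\in\g^2$.

If $\beta$ and $\delta$ cross, then $\{v_\beta^2,v_\delta^2\}$ is a nonzero multiple of $v_\beta v_\delta$, so $v_\beta v_\delta\in\g^2$. Given arbitrary $\gamma$ and $\delta$, choose $\beta$ crossing both. Then
$$
\{v_\gamma^2,v_\beta v_\delta\}=2\{v_\gamma,v_\beta\}v_\gamma v_\delta+2\{v_\gamma,v_\delta\}v_\gamma v_\beta
$$
shows that $v_\gamma v_\delta\in\g^2$. Thus $\g^2=S^2V=\mathfrak{sp}(V)$. Each $S^jV$ is an irreducible $\mathfrak{sp}(V)$-module, so $\g^j$ is either $0$ or $S^jV$. In the second case $\g^{j-1}\supset\{V,S^jV\}=S^{j-1}V$.

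It remains to see that $\g^j\neq0$ for infinitely many $j$, that is, that $\hat\g$ is infinite dimensional. Let $h(\tau)$ be the restriction of $\ell_\delta$ to a twist line of a curve $\gamma$ crossing $\delta$. The translates $h(\tau+\nu\ell_\gamma)$, $\nu\in\Z$, are restrictions of simple length functions. The function $h''$ is nonzero and integrable, since $h$ is strictly convex with finite slopes at infinity. Taking Fourier transforms, we see that its translates are linearly independent. Hence the simple length functions span an infinite dimensional space. Being analytic, so do their Taylor series at $X$.
\end{proof}

\begin{proposition}\label{prop:dense}
Let $X\in T(S)$, and let $F$ be a definable real analytic function on $\mathcal S_X^N$. If $F$ vanishes on the jets of all mapping classes, then $F=0$.
\end{proposition}

\begin{proof}
The group $\G$ acts on the connected manifold $\mathcal S_X^N$ by composition. We claim that the action is transitive. The vector fields of the fractional twists span every tangent space of $T(S)$, so $\G$ is transitive on $T(S)$. Hence every orbit in $\mathcal S^N_X$ contains a jet whose target is the point given by Lemma \ref{lem:lie}. At such a jet, the Lie algebra generated by the prolonged vector fields spans the tangent space. By the orbit theorem \cite{Su} every orbit is open, and the claim follows.

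For simple closed curves $\beta_1,\ldots,\beta_r$, the function
$$
(a_1,\ldots,a_r)\mapsto F\big(j^N_X(\phi^{\beta_1}_{a_1}\circ\cdots\circ\phi^{\beta_r}_{a_r})\big)
$$
is definable and analytic on $\R^r$, and it vanishes on $\Z^r$. A definable analytic function on $\R$ which vanishes on $\Z$ vanishes on an interval, hence identically. Applying this to one variable at a time, we see that $F$ vanishes on all jets of elements of $\G$. These fill $\mathcal S_X^N$.
\end{proof}

\begin{lemma}\label{lem:lengths}
At every point $X$, the $N$-jets of the functions $\ell_\gamma^2$, for $\gamma$ simple, are Zariski dense in the space of $N$-jets of functions.
\end{lemma}

\begin{proof}
Let $Q$ be a polynomial which vanishes on these jets, and fix a simple closed curve $\delta$. The function $\Theta\mapsto Q(j^N_X(\ell_\delta^2\circ\Theta))$ on $\mathcal S_X^N$ vanishes on mapping classes. By Proposition \ref{prop:dense} it is zero. By Darboux's theorem, every germ with positive value and nonzero differential at $X$ has the form $\ell_\delta^2\circ\Theta$. So $Q$ vanishes on an open set, and $Q=0$.
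\end{proof}

\section{Differential equations for the complex structure}

We call a $d$-tuple $f$ of complex-valued real analytic germs {\it involutive} if the differentials $df_a$ are linearly independent over $\C$ and $\{f_a,f_b\}=0$ for all $a,b$. The same word is used for jets of such tuples.

Let $m=(m_1,\ldots,m_d)$ be algebraically independent rational functions on $\M$, lifted to $T(S)$. They are invariant under the pure mapping class group. They are local holomorphic coordinates on a connected, dense, open set $\Omega\subset T(S)$. Both $m$ and $\bar m$ are involutive on $\Omega$, because $\omega$ is of type $(1,1)$. We show that they satisfy no other equations. Below, mapping classes are always pure; only products of Dehn twists were used in Proposition \ref{prop:dense}.

\begin{theorem}\label{thm:main}
Let $P$ be a polynomial with tame coefficients in the values and the partial derivatives, with respect to Fenchel-Nielsen coordinates, of two $d$-tuples of functions. If $P(m,\bar m)=0$ on $\Omega$, then $P(f,f')=0$ for all involutive tuples $f$ and $f'$.
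\end{theorem}

Let $N\geq 1$ be at least the order of $P$. Consider the complex vector space of $N$-jets at $0$ of maps $\R^{2d}\to\C^d\times\C^d$. Let $W$ be the Zariski closure in this space of the jets of $(m,\bar m)\circ\Psi$, where $\Psi$ ranges over all symplectic germs $(\R^{2d},0)\to\Omega$. The set $W$ is invariant under $G_N$, hence under its complexification $G_N(\C)$. In particular, it makes sense to say that a pair of tuples on $T(S)$ has its jet in $W$ at a point, without naming a symplectic chart.

The next lemma is where Theorem 1 is used.

\begin{lemma}\label{lem:separate}
For every simple closed curve $\gamma$ and every $a\in\R$, the pair $(m\circ\phi^\gamma_a,\bar m)$ has its jet in $W$ at every point of $\Omega\cap(\phi_a^\gamma)^{-1}(\Omega)$.
\end{lemma}

\begin{proof}
Use Fenchel-Nielsen coordinates $(\ell,\tau,x)$ with $\gamma=\gamma_1$, where $x$ now stands for the other lengths and twists. Let $Q$ be a polynomial which vanishes on $W$. Since translations in these coordinates are symplectic, $Q(m,\bar m)=0$ on $\Omega$. By analytic continuation it is enough to prove that $Q(m\circ\phi_a^\gamma,\bar m)=0$ on some open set.

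Choose a surface $X_0$ with only $\gamma$ pinched, near which the poles of $m$ lie in the boundary divisor. By Theorem 1 we have $m=q^{-p}M(\ell,q,x)$ near $X_0$, with $M$ holomorphic and $p\geq0$. Hence
$$
m\circ\phi^\gamma_a=(\kappa q)^{-p}M(\ell,\kappa q,x),\qquad \bar m=\bar q^{-p}M^*(\ell,\bar q,x),
$$
where $\kappa=e^{2\pi ia}$ and $M^*$ is holomorphic. The derivatives of $\theta$ and $q$ are
$$
\partial_\tau\theta=\frac{2\pi}{\ell},\quad \partial_\ell\theta=-\frac{\theta}{\ell},\quad \partial_\tau q=\frac{2\pi i}{\ell}\,q,\quad \partial_\ell q=\Big(\frac{2\pi^2}{\ell^2}-\frac{i\theta}{\ell}\Big)q .
$$
The last two equations also hold with $\kappa q$ in place of $q$. It follows that
$$
Q(m\circ\phi^\gamma_a,\bar m)=\mathcal F(\theta;\ell,\kappa q,\bar q,x).
$$
Here $\mathcal F(\theta;\ell,U,V,x)$ is independent of $a$. It is a polynomial in $\theta$, $1/\ell$, $1/U$, $1/V$ whose coefficients are holomorphic in $(\ell,U,V,x)$ near $(0,0,0,x^0)$. We know that $\mathcal F(\theta;\ell,q,\bar q,x)=0$, and we claim that $\mathcal F=0$.

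Replacing $\theta$ by $\theta+2\pi\nu$, $\nu\in\Z$, does not change $q$. So the coefficient of each power of $\theta$ vanishes separately. After clearing denominators, such a coefficient is a holomorphic function $\sum F_{jk}(\ell,x)U^jV^k$ which vanishes for $U=\rho e^{i\theta}$ and $V=\rho e^{-i\theta}$, where $\rho=e^{-2\pi^2/\ell}$. Suppose that it is nonzero, and let $e$ be the least value of $j+k$ with $F_{jk}\not\equiv0$. Dividing by $\rho^e$ gives
$$
\sum_{j+k=e}F_{jk}(\ell,x)e^{i(j-k)\theta}=O(\rho)
$$
uniformly in $\theta$, for real $x$ and $\ell\to0^+$. Taking Fourier coefficients, we find that each $F_{jk}(\cdot,x)$ with $j+k=e$ vanishes to infinite order at $\ell=0$. Being holomorphic, it is zero. This contradiction proves the claim and the lemma.
\end{proof}

\begin{lemma}\label{lem:W}
The set $W$ contains every pair of involutive jets.
\end{lemma}

\begin{proof}
Fix $X\in\Omega$, a symplectic chart at $X$, and a polynomial $Q$ which vanishes on $W$. Consider the real analytic function
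$$
\mathcal P(\Theta)=Q\big(j^N_X(m\circ\Theta),\,j^N_X\bar m\big),
$$
defined near the identity in $\mathcal S^N_X$. Suppose that it is not identically zero, and let $\mathcal P_0$ be the lowest homogeneous part of its Taylor series at the identity. This is a nonzero polynomial on the $(N+1)$-jets of functions modulo constants. By Lemma \ref{lem:separate}, $\mathcal P$ vanishes along every curve $a\mapsto j^N_X\phi^\gamma_a$. So $\mathcal P_0$ vanishes on the tangent vectors to these curves, which are the jets of $\pm\ell_\gamma^2/2$. This contradicts Lemma \ref{lem:lengths}. Thus $\mathcal P=0$.

Identify the jets at different points by translations in Fenchel-Nielsen coordinates. We have shown that
$$
(j^N_{X'}m\circ\Psi,\ j^N_X\bar m)\in W
$$
for all $X'$ near $X$ and all $\Psi\in G_N$ near the identity. Since $W$ is Zariski closed, this holds for all $\Psi\in G_N(\C)$. By the holomorphic Darboux theorem, an involutive tuple is, up to additive constants, the first half of a system of symplectic coordinates. So $G_N(\C)$ is transitive on the involutive jets with a given value. The values $m(X')$ fill an open subset of $\C^d$. Therefore $(\xi,j^N_X\bar m)\in W$ for every involutive jet $\xi$.

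Now let $G_N(\C)$ act on both entries. We find that $(\xi,\xi')\in W$ for all involutive $\xi$ and all involutive $\xi'$ with value $\bar m(X)$. These values also fill an open set as $X$ varies, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard $P$ as a function $P(Y;\xi)$ of a point $Y$ and a jet $\xi$ at $Y$. Fix $X\in\Omega$ and put $\xi=j^N_X(m,\bar m)$. The function
$$
\Theta\mapsto P\big(\Theta(X);\ \xi\circ\Theta^{-1}\big)
$$
on $\mathcal S^N_X$ is definable and analytic. If $\Theta$ is the jet of a mapping class, then $\xi\circ\Theta^{-1}$ is the jet of $(m,\bar m)$ at $\Theta(X)$, so the function vanishes at $\Theta$. By Proposition \ref{prop:dense} it vanishes identically. As $X$ and $\Theta$ are arbitrary, the polynomial $P(Y;\cdot)$ vanishes on $W$ for every $Y\in T(S)$. Lemma \ref{lem:W} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 4]
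(i) The change to shear coordinates is tame, so we may use Fenchel-Nielsen coordinates. The entries of $J$ are universal rational functions of the first derivatives of $(m,\bar m)$, with the Jacobian determinant as denominator. After clearing denominators, an equation for $J$ becomes an equation $P(m,\bar m)=0$. Holomorphic coordinates $f$ of another complex structure which is K\"ahler with respect to $\omega$ are involutive. Apply Theorem \ref{thm:main} to $(f,\bar f)$.

(ii) The inverse of the matrix $(g_{a\bar b})$ is a constant multiple of $(\{m_a,\bar m_b\})$. The derivatives with respect to $m$ and $\bar m$ are expressed through Fenchel-Nielsen derivatives by the inverse of the Jacobian matrix. So the given identity again becomes an equation $P(m,\bar m)=0$. Every finite jet of a K\"ahler metric is the jet of a real analytic one. A Darboux chart carries the germ of such a metric to $T(S)$, taking its K\"ahler form to $\omega$ and its coordinates to an involutive tuple $f$. Apply Theorem \ref{thm:main} to $(f,\bar f)$.

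(iii) Here $d=1$ and $m=t$. Every positive function is the density of a K\"ahler metric. So by (ii) the partial derivatives of the Weil-Petersson density are algebraically independent over $\C(t,\bar t)$. By a theorem of Zograf and Takhtajan \cite{ZT}, this density is a nonzero constant times $\partial c/\partial\bar t$. Hence the derivatives of $c$ of order at most $k$ generate a field of transcendence degree at least $k(k+1)/2$ over $\C(t,\bar t)$.

Suppose that $c$ satisfies a nontrivial equation. Order the derivatives by total order, and then by the order in $t$. Choose an equation whose highest derivative $\partial^\alpha c$ is as low as possible and occurs with the least possible degree. Then the partial derivative of the equation with respect to $\partial^\alpha c$ does not vanish identically on $c$. Differentiating the equation therefore expresses each $\partial^{\alpha+\beta}c$, $\beta\neq 0$, rationally in lower derivatives. Only $O(k)$ derivatives of order at most $k$ are not of this form. This contradicts the quadratic lower bound.
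\end{proof}

\begin{remark}
In Theorem \ref{thm:main} the coefficients must be definable on all of $T(S)$. By Theorem 3, definability on each Bers region is not enough, since $m$ itself has that property.
\end{remark}

\section{Algebraic arcs and algebraic points}

We first show that no trace varies algebraically along an algebraic arc in moduli space, unless it is constant.

\begin{proposition}\label{prop:arc}
Let $\sigma:I\to T(S)$ be a continuous arc such that the map $\pi\circ\sigma$ is semialgebraic. Let $\delta$ be a closed curve. If $\tr_\delta\circ\sigma$ is semialgebraic, then it is constant.
\end{proposition}

\begin{proof}
It is enough to prove that $\tr_\delta\circ\sigma$ is constant on some subinterval of each subinterval of $I$, so we may shrink $I$ freely. Let $\M'$ be a level cover of $\M$, chosen so that $\M'$ is a smooth quasiprojective variety and $T(S)\to\M'$ is an unramified covering. Let $\M''$ be the complex conjugate variety, whose universal cover is $T(\bar S)$. The map $\M'\to\M$ is finite. So, after shrinking $I$, the projections of $\sigma$ to $\M'$ and $\M''$ and the function $\tr_\delta\circ\sigma$ are given by analytic algebraic functions of the parameter.

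These functions are meromorphic on a compact Riemann surface which contains $I$. Removing a finite set from it, we obtain a Riemann surface $\Sigma$ with a holomorphic map $\Sigma\to\M'\times\M''$ and a holomorphic function $h$ which extends $\tr_\delta^2\circ\sigma$. Lift the map to
$$
\tilde\Sigma\to T(S)\times T(\bar S)
$$
so that it equals $(\sigma,\bar\sigma)$ on a lift of a subinterval of $I$.

By simultaneous uniformization \cite{Be}, $T(S)\times T(\bar S)$ is the space of quasifuchsian groups, and $\tr_\delta^2$ extends to a holomorphic function on it. This extension omits the interval $[0,4]$, because $\delta$ is loxodromic in every quasifuchsian group. Its pull-back to $\tilde\Sigma$ agrees with $h$ along an arc, hence everywhere. Thus $h$ omits $[0,4]$ on $\Sigma$. A nonconstant meromorphic function on a compact Riemann surface omits only finitely many values on the complement of a finite set. Therefore $h$ is constant.
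\end{proof}

\begin{proof}[Proof of Theorem 5]
We use Pila's form \cite{Pi} of the theorem of Pila and Wilkie \cite{PW}. Let $Y\subset\R^N$ be definable in an o-minimal structure, and suppose that $Y$ contains no infinite connected semialgebraic set. Then, for all $D$ and $\epsilon$, the number of points of $Y$ whose coordinates are algebraic of degree at most $D$ and height at most $H$ is $O(H^\epsilon)$.

Fix one of the standard affine charts of the projective space containing $\M$, and identify it with a real vector space. Let
$$
Y=\{(\tr_{\delta_1}(X),\ldots,\tr_{\delta_r}(X),\pi(X)):\ X\in\B,\ \pi(X)\text{ lies in the chart}\}.
$$
This set is definable by Theorem 3. An infinite connected semialgebraic subset of $Y$ would contain a nonconstant semialgebraic arc. Since the traces embed $T(S)$, this arc would come from a nonconstant continuous arc in $T(S)$. By Proposition \ref{prop:arc} all $r$ traces would be constant along it, which is impossible.

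Hence the counting theorem applies to $Y$. If a complex number has degree at most $D$ and height at most $H$, then its real and imaginary parts have degree at most $2D^2$ and height at most $4H^2$. Summing over the finitely many charts, and replacing $\epsilon$ by $\epsilon/2$, we obtain the theorem.
\end{proof}

\end{document}
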